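\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thmabc}{Theorem}
\renewcommand{\thethmabc}{\Alph{thmabc}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\Ab}{\overline{\mathcal{A}}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcY}{\mathcal{Y}}
\newcommand{\msfQ}{\mathsf{Q}}
\newcommand{\lri}{\mathfrak{o}}
\newcommand{\bfx}{\boldsymbol{x}}
\newcommand{\bfz}{\boldsymbol{z}}
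\newcommand{\dimv}{\operatorname{\underline{dim}}}
\newcommand{\define}[1]{\textbf{\textit{#1}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}

\title[Representation type and uniformity]{Hall numbers, representation type,
and the uniformity of submodule zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mcA$ be a ring whose additive group is free of finite rank. We prove that
the submodule zeta functions of all $\mcA$-lattices are finitely uniform if and
only if $\mcA\otimes\Qb$ has tame representation type. They are all uniform if
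and only if $\mcA\otimes\Qb$ has finite representation type and its
indecomposable modules are Galois-invariant. The main tool is an identity, valid
for every finite-dimensional algebra over $\F_q$, which expresses submodule zeta
functions over $\F_q[[t]]$ in terms of Hall numbers over $\F_q$. For arbitrary
sums of the root lattices $M_\alpha$ of a Dynkin quiver, we show that a single
rational function, with an explicit denominator indexed by the positive roots,
gives the zeta function over every compact discrete valuation ring.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

We determine the rings whose submodule zeta functions are all finitely uniform,
and those for which they are all uniform. A submodule zeta function counts the
finite-index sublattices of $\Z^n$ that are stable under a ring of matrices. Its
Euler factor at a prime $p$ is rational in $p^{-s}$. The \emph{uniformity
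problem}, which goes back to Grunewald, Segal, and Smith~\cite{GSS}, asks when
one rational function in $p$ and $p^{-s}$, or finitely many, account for almost
all of these factors.

In general the factors involve numbers of $\F_p$-points of
varieties~\cite{dSG}, and du Sautoy showed that elliptic curves do
occur~\cite{dS}. Positive results have been obtained family by family. They
include semisimple algebras (Solomon~\cite{Sol}), algebras generated by one
matrix (Rossmann~\cite{Ros17}), dual star quivers represented by complete flags
(Maglione and Voll~\cite[Thm.~F]{MV}, by means of Hall--Littlewood--Schubert
series), and forest quivers represented by identity maps (Lee, Maglione, and
Voll~\cite{LMV}). We give a criterion that applies to all rings. There are three
main outcomes.

(1) The line between finitely uniform and non-uniform behaviour is Drozd's line
between \emph{tame} and \emph{wild} algebras; see Theorems~\ref{thm:A}
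and~\ref{thm:B}. This is not explained by a classification of the objects being
counted. The finite quotients of a $p$-adic lattice are modules over
$\mcA\otimes\Z_p$. Even for the quiver $\bullet\to\bullet$, classifying these
contains the wild problem of classifying the subgroups of finite abelian
$p$-groups up to automorphisms.

(2) Over $\F_q[[t]]$, every submodule zeta function of the kind considered here
is a quotient of two generating series that involve only modules over the
\emph{residue field}; see Theorem~\ref{thm:C}. For algebras of finite
representation type this yields rationality, with explicit denominators and
degree bounds, in every characteristic; see Theorem~\ref{thm:D}.

(3) For quivers we obtain an analog of \emph{Gabriel's theorem}
(Corollary~\ref{cor:gabriel}). In Dynkin type no primes need to be excluded; see
Theorem~\ref{thm:E}.

\section{Main objects and main results}\label{sec:main}

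Standard terminology is collected in Section~\ref{sec:not}. Throughout, $\mcA$
is a unital ring whose additive group is free of finite rank, and
$\Ab=\mcA\otimes\Qb$. We write $\lri$ for a compact discrete valuation ring
(cDVR) of any characteristic and $q$ for the size of its residue field.

\subsection{Uniformity and representation type}

An \define{$\mcA$-lattice} is an $\mcA$-module $V$ that is free of finite rank
over $\Z$. Put $V(\lri)=V\otimes\lri$. Fix orthogonal idempotents
$e_1,\dots,e_l\in\mcA$ with sum $1$; the choice $l=1$ is allowed.

\begin{defn}
The \define{local submodule zeta function} of $V$ over $\lri$ is
\[
 \zeta_{V(\lri)}(\bfx)=\sum_{\Lambda}\ \prod_{i=1}^l
 x_i^{\operatorname{length}_{\lri}e_i(V(\lri)/\Lambda)}\in\Z[[x_1,\dots,x_l]],
\]
where $\Lambda$ ranges over the $\mcA\otimes\lri$-submodules of finite index in
$V(\lri)$. Setting all $x_i$ equal to $q^{-s}$ gives
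$\zeta_{V(\lri)}(s)=\sum_\Lambda|V(\lri):\Lambda|^{-s}$. We call $V$
\define{finitely uniform} if there are $W_1,\dots,W_r\in\Q(Y,x)$ such that, for
almost every prime $p$, we have $\zeta_{V(\Z_p)}(s)=W_j(p,p^{-s})$ for some $j$.
We call $V$ \define{uniform} if one can take $r=1$.
\end{defn}

If $F/\Q$ is a finite Galois extension unramified at $p$ and $q=p^f$, then
$\Frob_q\subseteq\Gal(F/\Q)$ denotes the class of $f$th powers of Frobenius
elements at $p$. We count algebras of finite representation type as tame.

\begin{thmabc}\label{thm:A}
The following are equivalent.
\begin{enumerate}
\item The algebra $\Ab$ is tame.
\item Every $\mcA$-lattice is finitely uniform.
\item For every $\mcA$-lattice $V$ there are a finite Galois extension $F/\Q$
and rational functions $W_\sigma\in\Q(Y,\bfx)$, for $\sigma\in\Gal(F/\Q)$, such
that
\[
 \zeta_{V(\lri)}(\bfx)=W_\sigma(q,\bfx)
\]
for all cDVRs $\lri$ of sufficiently large residue characteristic and all
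$\sigma\in\Frob_q$.
\end{enumerate}
\end{thmabc}

\begin{thmabc}\label{thm:B}
Every $\mcA$-lattice is uniform if and only if $\Ab$ has only finitely many
indecomposable modules and each of them is isomorphic to all its Galois
conjugates.
\end{thmabc}

\begin{remark}
Theorem~\ref{thm:A} contains the finite uniformity statements that follow from
\cite{Sol,Ros17}. It also applies, for instance, to all string algebras, and
hence to the sublattices stable under two matrices $a,b$ with $ab=ba=0$. Both
theorems concern the totality of $\mcA$-lattices. Individual lattices over wild
rings may well be uniform, as the examples in \cite{MV,LMV} show.
\end{remark}

\subsection{Lattices and Hall numbers}

Let $A$ be a finite-dimensional algebra over $k=\F_q$. Take one variable $z_M$
for each indecomposable $A$-module $M$, and put $\bfz^X=\prod_Mz_M^{m_M}$ if
$X\cong\bigoplus_MM^{m_M}$.

\begin{defn}
The \define{fine submodule series} of an $A$-module $V$ is
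\[
 \mathsf{Z}_V(\bfz)=\sum_\Lambda\bfz^{V[[t]]/\Lambda},
\]
where $\Lambda$ ranges over the $A[[t]]$-submodules of finite index in $V[[t]]$
and the quotient is regarded as an $A$-module.
\end{defn}

The substitution $z_M=\bfx^{\dimv M}$ recovers the zeta function over $k[[t]]$.
Let $g(W,X)$ be the number of submodules $U\leq W$ with $W/U\cong X$. This is a
sum of Hall numbers.

\begin{thmabc}\label{thm:C}
For every $A$ and every $A$-module $V$ we have
\[
 \mathsf{Z}_V(\bfz)=\prod_{M\text{ indecomposable}}
 \bigl(1-|\Hom_A(V,M)|\,z_M\bigr)\cdot\sum_Xg(V\oplus X,X)\,\bfz^X .
\]
\end{thmabc}

\begin{ex}
For $A=k$ and $V=k^n$ the sum is
$\sum_m\binom{n+m}{m}_qz^m=\prod_{i=0}^n(1-q^iz)^{-1}$. The product cancels the
last factor, which leaves the classical formula
$\prod_{i=0}^{n-1}(1-q^iz)^{-1}$.
\end{ex}

For indecomposable $M$, let $q_M$ be the size of the residue field of
$\End_A(M)$, and define $h_M\in\N_0$ by $|\Hom_A(V,M)|=q_M^{h_M}$.

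\begin{thmabc}\label{thm:D}
If $A$ has finitely many indecomposable modules, then
\[
 \mathsf{Z}_V(\bfz)\cdot\prod_M\prod_{i=0}^{h_M-1}(1-q_M^iz_M)
\]
is a polynomial over $\Z$ of degree at most $h_M$ in each variable $z_M$.
\end{thmabc}

This has the shape of Solomon's first conjecture on orders in semisimple
algebras, proved by Bushnell and Reiner~\cite{BR}, with indecomposable modules
in place of simple ones.

\subsection{Quiver representation zeta functions}

Let $\mcA=\Z\msfQ$ be the path ring of an acyclic quiver $\msfQ$, with its
vertex idempotents. Then $\zeta_{V(\lri)}$ is the representation zeta function
of Lee and Voll~\cite{LV}. The classification of quivers by representation type
(see~\cite{SS}) turns Theorems~\ref{thm:A} and~\ref{thm:B} into the following
statement.

\begin{cor}\label{cor:gabriel}
Let $\msfQ$ be connected and acyclic. All $\Z\msfQ$-lattices are uniform if and
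only if $\msfQ$ is a Dynkin quiver. They are all finitely uniform if and only if
$\msfQ$ is a Dynkin or an extended Dynkin quiver.
\end{cor}

A non-uniform example for the Kronecker quiver was given in
\cite[Prop.~3.13]{LV}.

Let $\msfQ$ be Dynkin. For each positive root $\alpha$, reflection functors
produce a $\Z\msfQ$-lattice $M_\alpha$ which, over every field, becomes the
indecomposable representation of dimension vector $\alpha$; see
Section~\ref{sec:dynkin}. Every $\Z\msfQ$-lattice becomes a direct sum of such
lattices after inverting finitely many primes.

\begin{thmabc}\label{thm:E}
Let $\msfQ$ be a Dynkin quiver, let $V=\bigoplus_\alpha M_\alpha^{v_\alpha}$,
and put $h_\alpha=\dim\Hom_{\Q\msfQ}(V\otimes\Q,M_\alpha\otimes\Q)$. There is a
polynomial $\mathsf{N}_V\in\Z[Y,(z_\alpha)_\alpha]$, of degree at most
$h_\alpha$ in $z_\alpha$, such that for every cDVR $\lri$
\[
 \zeta_{V(\lri)}(\bfx)=
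 \frac{\mathsf{N}_V\bigl(q,(\bfx^\alpha)_\alpha\bigr)}
 {\prod_{\alpha>0}\prod_{i=0}^{h_\alpha-1}(1-q^i\bfx^\alpha)} .
\]
\end{thmabc}

In the language of \cite{LMV}, these zeta functions are \emph{strongly uniform}.
The representations treated there are rigid, whereas the multiplicities
$v_\alpha$ in Theorem~\ref{thm:E} are arbitrary. By Theorem~\ref{thm:C}, the
numerator is determined by finitely many Hall polynomials.

\subsection{Main ideas and structure of the paper}

In Section~\ref{sec:hall} we view a finite quotient of $V[[t]]$ as an $A$-module
with a nilpotent endomorphism, and we remove the nilpotency condition with
Fitting's lemma. This is a familiar device in counting nilpotent matrices; for
counts of modules with nilpotent endomorphisms see Schiffmann~\cite{Sch}. The
sequences $0\to U\to V\oplus X\to X\to0$ that appear are those used by Riedtmann
and Zwara to describe degenerations of modules; see~\cite{Zwa}. We then express
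Hall numbers through sizes of Hom-spaces, by a recursion of the kind used by
Lov\'asz~\cite{Lov} and Ringel~\cite{Rin90}.

In Section~\ref{sec:tame} we evaluate the resulting sums for tame algebras,
using Crawley-Boevey's description of their modules~\cite{CB91}.

Section~\ref{sec:wild} treats wild algebras. For wild quivers, Ringel realized
all projective varieties as quiver Grassmannians~\cite{Rin18}, extending a
theorem of Reineke. We have to handle arbitrary wild algebras, and we have to
exclude cancellation among the varieties that contribute to one coefficient. To
this end we extract from the zeta functions the point count of a variety
\emph{all} of whose components map non-trivially to a Jacobian. The construction
uses ideas on modules of finite endolength~\cite{CB92}. It also uses the right
adjoint of a representation embedding, as do Gregory and Prest~\cite{GP},
following Nagase.

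In Section~\ref{sec:dynkin} we show that, in Dynkin type, the zeta function
depends on $\lri$ only through its residue field.

\section{Notation and preliminaries}\label{sec:not}

\subsection{Modules}

Modules over an algebra over a field $L$ have finite dimension over $L$, unless
they arise by restricting scalars. Sums over modules are taken over isomorphism
classes. We write $\hom(V,X)=\dim_L\Hom(V,X)$; if $V$ is defined over a subring
of $L$, or over $\Z$, this means $\hom(V\otimes L,X)$. We put
$\dimv X=(\dim e_iX)_i$. The sets of surjective and of injective homomorphisms
are denoted by $\Sur$ and $\Inj$.

Let $X=\bigoplus_MM^{m_M}$ be a module over a finite algebra. Modulo its
radical, $\End X$ is $\prod_M\Mat_{m_M}(\F_{q_M})$. Since $\Mat_m(\F_q)$ has
$q^{m^2-m}$ nilpotent elements~\cite{FH}, we have
\begin{equation}\label{eq:aut}
 \frac{|\Aut X|}{|\End X|}=\prod_M\prod_{i=1}^{m_M}(1-q_M^{-i}),\qquad
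 \frac{\#\{t\in\End X\text{ nilpotent}\}}{|\End X|}=\prod_Mq_M^{-m_M}.
\end{equation}

\subsection{Representation type}\label{subsec:type}

The algebra $\Ab$ is \define{tame} if, in each dimension, its indecomposable
modules lie in finitely many one-parameter families. By Drozd's
theorem~\cite{Dro} it is otherwise \define{wild}. We use the following
properties of the two types.

\begin{thm}[Crawley-Boevey {\cite[Sec.~5]{CB91}}]\label{thm:CB}
Let $\Ab$ be tame and $n\in\N$. There are finitely many rings
$R_i=\Qb[u,f_i(u)^{-1}]$ and $\Ab$--$R_i$-bimodules $T_i$, free of finite rank
over $R_i$, such that:
\begin{enumerate}
\item the functors $T_i\otimes_{R_i}-$ preserve indecomposability,
non-isomorphism, and almost split sequences;
\item all but finitely many indecomposable $\Ab$-modules of dimension at most
$n$ have the form $T_i(c,j)=T_i\otimes_{R_i}R_i/(u-c)^j$.
\end{enumerate}
\end{thm}

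For fixed $i$ and $c$ the modules $T_i(c,j)$, $j\in\N$, form a \define{tube}.
Its almost split sequences are
\begin{equation}\label{eq:AR}
 0\to T_i(c,j)\to T_i(c,j-1)\oplus T_i(c,j+1)\to T_i(c,j)\to0 .
\end{equation}

\begin{thm}[see {\cite[Ch.~XIX]{SS}}]\label{thm:wild}
Let $\Ab$ be wild and let $\overline S$ be a finite-dimensional $\Qb$-algebra.
There is a finite-dimensional $\Ab$--$\overline S$-bimodule whose tensor functor
is exact and maps non-isomorphic $\overline S$-modules to non-isomorphic
$\Ab$-modules.
\end{thm}

\subsection{Large residue characteristic}

The next result is standard. Hermite normal forms express $\zeta_{V(\lri)}$ as a
cone integral defined over $\Z$, and one resolution of singularities over $\Q$
evaluates this integral at almost all primes; see \cite{dSG,Ros15,LV}. The
comparison of the two characteristics is an instance of the transfer
principle~\cite{CL}.

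\begin{prop}\label{prop:denef}
For each $\mcA$-lattice $V$ there are $n_0\in\N$ and a finite product
$D(Y,\bfx)=\prod_i(1-Y^{a_i}\bfx^{b_i})$, with $a_i\in\Z$ and
$b_i\in\N_0^l\setminus\{0\}$, such that the following holds. If the residue
characteristic of $\lri$ is large enough, then
$\zeta_{V(\lri)}=\zeta_{V(\F_q[[t]])}$, and $D(q,\bfx)\zeta_{V(\lri)}(\bfx)$ is
a polynomial of total degree at most $n_0$.
\end{prop}

Theorems~\ref{thm:C}, \ref{thm:D}, and~\ref{thm:E} do not depend on this
proposition.

\section{Enumerating lattices by Hall numbers}\label{sec:hall}

In this section $A$ is a finite-dimensional algebra over $k=\F_q$.

\subsection{Proof of Theorem~\ref{thm:C}}

A finite $A[[t]]$-module is an $A$-module $X$ with a nilpotent endomorphism $t$.
A homomorphism $V[[t]]\to X$ is the same as an element $\varphi\in\Hom_A(V,X)$.
By Nakayama's lemma it is onto if and only if $\varphi(V)+tX=X$. The group
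$\Aut_AX$ acts freely on these pairs $(\varphi,t)$, and its orbits correspond to
the kernels $\Lambda$. Thus
\begin{equation}\label{eq:nil}
 \mathsf{Z}_V(\bfz)=\sum_X
 \frac{\#\{(\varphi,t)\in\Sur(V\oplus X,X)\mid t\text{ nilpotent}\}}
 {|\Aut X|}\,\bfz^X .
\end{equation}

Now let $(\varphi,t)\colon V\oplus X\to X$ be any homomorphism. By Fitting's
lemma there is a unique decomposition $X=X'\oplus X''$ into $t$-stable
submodules such that $t'=t|_{X'}$ is nilpotent and $t''=t|_{X''}$ is invertible.
Write $\varphi=(\varphi',\varphi'')$. As $X''\subseteq tX$, the map
$(\varphi,t)$ is onto if and only if $(\varphi',t')$ is onto. There is no
condition on $(\varphi'',t'')\in\Hom(V,X'')\times\Aut X''$. If
$X\cong X'\oplus X''$, the number of decompositions of $X$ with summands of
these types is $|\Aut X|/(|\Aut X'||\Aut X''|)$. Therefore
\begin{equation}\label{eq:master}
 \sum_X\frac{|\Sur(V\oplus X,X)|}{|\Aut X|}\,\bfz^X
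 =\mathsf{Z}_V(\bfz)\cdot\sum_{X''}|\Hom(V,X'')|\,\bfz^{X''}.
\end{equation}
The coefficients on the left are the numbers $g(V\oplus X,X)$. By the
Krull--Schmidt theorem the last sum equals $\prod_M(1-|\Hom(V,M)|z_M)^{-1}$.
\qed

\subsection{Proof of Theorem~\ref{thm:D}}

For each indecomposable $M$ choose a subfield $k_M\subseteq\End M$ that maps
onto the residue field. We have
\[
 g(V\oplus X,X)=\sum_U
 \frac{\#\{\iota\in\Inj(U,V\oplus X)\mid\operatorname{coker}\iota\cong X\}}
 {|\Aut U|},
\]
where $U$ ranges over the finitely many modules of dimension $\dim V$. For
$X=\bigoplus_MM^{m_M}$, a map $\iota\colon U\to V\oplus X$ consists of a map
$\iota_0\colon U\to V$ and, for each $M$, an $m_M$-tuple in $\Hom(U,M)$. Let
$W_M$ be the $k_M$-span of this tuple and $w_M=\dim_{k_M}W_M$.

Fix a basis of each subspace of $\Hom(U,M)$. An element of
$\prod_M\GL_{m_M}(k_M)\leq\Aut X$ turns each tuple into the chosen basis of
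$W_M$, followed by zeros. It thus turns $\iota$ into the direct sum of a map
$\iota'\colon U\to V\oplus\bigoplus_MM^{w_M}$ and the map
$0\to\bigoplus_MM^{m_M-w_M}$. By cancellation, $\iota$ is injective with
cokernel $X$ if and only if $\iota'$ is injective with cokernel
$\bigoplus_MM^{w_M}$. This condition depends on $(U,\iota_0,(W_M)_M)$, but not
on the $m_M$.

The number of $m$-tuples spanning $\F_q^w$ is $\prod_{i<w}(q^m-q^i)$, and
\[
 \sum_{m\geq0}\ \prod_{i=0}^{w-1}(q^m-q^i)\,z^m
 =\frac{|\GL_w(\F_q)|\,z^w}{\prod_{i=0}^w(1-q^iz)} .
\]
By Theorem~\ref{thm:C}, the series $\mathsf{Z}_V$ is therefore a finite linear
combination of products
\[
 \prod_M\frac{z_M^{w_M}(1-q_M^{h_M}z_M)}{\prod_{i=0}^{w_M}(1-q_M^iz_M)} .
\]
So it is rational, of degree at most $0$ in each variable, and its denominator
is a product of distinct factors $1-q_M^iz_M$ with $i\geq0$.

By \eqref{eq:nil} and \eqref{eq:aut}, the coefficient of $\bfz^X$ in
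$\mathsf{Z}_V$ is at most a constant times $\prod_Mq_M^{(h_M-1)m_M}$. Hence
$\mathsf{Z}_V$ is holomorphic on the polydisc $|z_M|<q_M^{1-h_M}$, and no factor
with $i\geq h_M$ occurs in its reduced denominator. \qed

\subsection{From surjections to homomorphisms}

For a sequence $\nu=(n_1,\dots,n_r)$ in $\N_0$, set
\[
 H_\nu(W,X)=\sum_{\dim X_i=n_i}
 \frac{|\Hom(W,X_1)|\,|\Hom(X_1,X_2)|\cdots|\Hom(X_r,X)|}
 {|\Aut X_1|\cdots|\Aut X_r|}.
\]
For $r=0$ this means $|\Hom(W,X)|$.

\begin{lem}\label{lem:sur}
If $\dim X=n$, then $|\Sur(W,X)|$ is a finite integral linear combination of the
$H_\nu(W,X)$ with all $n_i<n$. The coefficients depend only on $n$.
\end{lem}

\begin{proof}
Let $\rho_m(W,X)$ count the homomorphisms of rank $m$, and put
$\tau_m=|\Hom|-\sum_{j<m}\rho_j$. If $\dim U=m$, then $|\Sur(W,U)|=\tau_m(W,U)$
and $|\Inj(U,X)|=\tau_m(U,X)$. Factoring maps through their images gives
\[
 \rho_m(W,X)=\sum_{\dim U=m}\frac{\tau_m(W,U)\,\tau_m(U,X)}{|\Aut U|}.
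\]
By induction, $\rho_m$ is a universal integral combination of the $H_\nu$ with
all $n_i\leq m$. Finally, $|\Sur(W,X)|=\tau_n(W,X)$.
\end{proof}

\section{Tame algebras}\label{sec:tame}

In this section $\Ab$ is tame, $V$ is an $\mcA$-lattice, and $n\in\N$.

\subsection{Homomorphisms between families}

The next lemma is a weak form of the results of Bautista, Drozd, Zeng, and
Zhang~\cite{BDZZ}. We include a proof.

\begin{lem}\label{lem:nojump}
Let $T$ be one of the bimodules in Theorem~\ref{thm:CB}, let $j\in\N$, and let
$X$ be indecomposable. Then $\hom(X,T(c,j))$ and $\hom(T(c,j),X)$ are constant
on the set of those $c$ whose tube does not contain $X$.
\end{lem}

\begin{proof}
A free presentation of $X$ yields a matrix over the principal ideal domain
$\Qb[u,f^{-1}]$ whose kernel modulo $(u-c)^j$ is $\Hom(X,T(c,j))$. Its Smith
normal form shows that
\[
 \hom(X,T(c,j))=j\kappa+\sum\nolimits_i\min(j,l_i),
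\]
where $\kappa$ is independent of $c$ and the $l_i$ are the orders at $c$ of the
non-zero elementary divisors. If $X$ is not in the tube of $c$, then $\Hom(X,-)$
is exact on the sequences \eqref{eq:AR}. The left-hand side is then linear in
$j\geq0$, so all $l_i$ vanish. The second claim is dual.
\end{proof}

For an algebraically closed field $\Omega$, let $\ind_n(\Omega)$ be the set of
isomorphism classes of indecomposable $\mcA\otimes\Omega$-modules of dimension
at most $n$. Modules are given by tuples of matrices. Isomorphism,
indecomposability, and the values of $\hom$ and $\dimv$ are expressed by
first-order formulae in the matrix entries that do not depend on $\Omega$. A map
on $\ind_n(\Omega)$ is \define{definable} if it is given by such a formula
without parameters. Over $\Qb$ this means that it is constructible and
Galois-equivariant.

\begin{prop}\label{prop:param}
There are a finite reduced $\Q$-scheme $E$, a smooth (possibly empty or
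disconnected) curve $C$ over $\Q$ whose geometric components are rational, and a
definable bijection
\[
 \ind_n(\Qb)\longrightarrow
 E(\Qb)\sqcup\{(c,j)\mid c\in C(\Qb),\ 1\leq j\leq j_c\},
\]
where $j_c$ depends only on the geometric component of $c$, with the following
properties. Let the \define{label} of a point of $E$ be the point itself, and
let the label of $(c,j)$ consist of $j$ and the geometric component of $c$.
\begin{enumerate}
\item $\dimv X$ and $\hom(V,X)$ depend only on the label of $X$.
\item $\hom(X,X')$ depends only on the two labels and on whether or not $X$ and
$X'$ belong to the same point of $C$.
\end{enumerate}
\end{prop}

\begin{proof}
Algebraically closed fields eliminate imaginaries, so $\ind_n(\Qb)$ is in
definable bijection with the $\Qb$-points of a constructible set $I$ over $\Q$.
By Theorem~\ref{thm:CB}, up to a finite set, $I$ is the union of the images of
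finitely many injective constructible maps $c\mapsto T_i(c,j)$. In
characteristic zero these maps are birational onto their images. So
$\dim I\leq1$, and its one-dimensional geometric components are rational.

Galois conjugation preserves almost split sequences. Hence it permutes tubes and
preserves the position $j$ of a module in its tube. Let $C$ be the union of the
components with $j=1$. After removing a finite Galois-stable set, we may assume
that $C$ is a smooth curve and that each geometric component lies in the image
of one map $c\mapsto T_i(c,1)$. The map sending $(c,j)$ to the $j$th module in
the tube of $c$ is constructible and Galois-equivariant. Removing a further
finite Galois-stable set, we may assume that $\dimv(c,j)$, $\hom(V,(c,j))$, and
$\hom((c,j),(c,j'))$ are constant on each component, for $j,j'\leq n$. Let $E$
consist of the finitely many remaining points of $I$.

Now (1) holds, and (2) holds for two modules in the same tube. In the other
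cases, Lemma~\ref{lem:nojump} allows us to move either parameter within its
component, provided that it avoids the other one. This proves (2).
\end{proof}

\subsection{Counting over finite fields}

Let $F/\Q$ be the smallest Galois extension over which the points of $E$, the
geometric components of $C$, and the points at infinity of $C$ are defined. Call
a function $f$ of prime powers \define{$F$-uniform} if there are
$f_\sigma\in\Q(Y)$ such that $f(q)=f_\sigma(q)$ whenever $q$ is a power of a
sufficiently large prime and $\sigma\in\Frob_q$. These functions form a ring.

\begin{prop}\label{prop:coeff}
The coefficients of total degree at most $n$ of $\zeta_{V(\F_q[[t]])}(\bfx)$ are
$F$-uniform.
\end{prop}

\begin{proof}
By \eqref{eq:master} and Lemma~\ref{lem:sur}, it suffices to consider sums of
the following kind. They range over tuples $(X_0,\dots,X_r)$ of
$\mcA\otimes\F_q$-modules with fixed dimension vectors and dimensions at most
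$n$. The summand is a fixed Laurent monomial in the numbers $|\Hom(V,X_a)|$,
$|\Hom(X_a,X_b)|$, and $|\Aut X_a|$.

Proposition~\ref{prop:param} is a first-order statement with parameters in $F$.
So it holds over $\overline{\F}_p$, with the same numerical values, for almost
all $p$ and any homomorphism from the integers of $F$ to $\overline{\F}_p$. The
bijection is definable, so it commutes with the $q$-Frobenius map. The latter
acts on labels and on points at infinity through an element $\sigma\in\Frob_q$.
Every element of this class arises for a suitable homomorphism.

By Lang's theorem, modules over $\mcA\otimes\F_q$ correspond to
Frobenius-invariant isomorphism classes over $\overline{\F}_p$. The
indecomposable ones correspond to Frobenius orbits on indecomposables, and an
orbit of length $e$ has $q_M=q^e$. A tuple $(X_0,\dots,X_r)$ is thus given by
$\sigma$-invariant multiplicities on $E$, together with a finitely supported
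function $\lambda$ on the set of Frobenius orbits in $C(\overline{\F}_p)$. The
value of $\lambda$ at the orbit of $c$ lists the multiplicities of the modules
$(c,j)$ in the $X_a$.

The \emph{kind} of a Frobenius orbit is the pair $(e,\omega)$, where $e$ is its
length and $\omega$ is the $\sigma$-orbit of components that it meets. It has
$e/|\omega|$ points on each of these components. The \emph{type} of a tuple
records its multiplicities on $E$ and, for each kind and each non-zero value,
the number of orbits of this kind on which $\lambda$ takes this value. The
possible types form a finite set that depends only on $\sigma$. By
Proposition~\ref{prop:param}, the type determines all the numbers $\hom(V,X_a)$
and $\hom(X_a,X_b)$. By \eqref{eq:aut}, the summand is therefore a rational
function in $q$ that depends only on $\sigma$ and the type.

It remains to count the tuples of a given type. Their number is a polynomial in
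the numbers $N_{e,\omega}$ of orbits of each kind. If $\sigma^m$ moves a
component, then the $q^m$-Frobenius has no fixed points on it. Otherwise it has
$q^m+1-b$ fixed points, because the component has genus zero. Here $b$ is the
number of its points at infinity fixed by $\sigma^m$. By M\"obius inversion,
$N_{e,\omega}$ is a polynomial in $q$ that depends only on $\sigma$.
\end{proof}

\begin{cor}\label{cor:tame}
If $\Ab$ is tame, then statement (3) of Theorem~\ref{thm:A} holds, with
$D\cdot W_\sigma\in\Q(Y)[\bfx]$. If $\Ab$ has finitely many indecomposables, all
Galois-invariant, then one may take $F=\Q$.
\end{cor}

\begin{proof}
Take $n=n_0$ and $D$ as in Proposition~\ref{prop:denef}. The coefficients of the
polynomial $D(q,\bfx)\zeta_{V(\lri)}(\bfx)$ are $F$-uniform by
Proposition~\ref{prop:coeff}. In the second case $C$ is empty and the points of
$E$ are rational.
\end{proof}

\section{Wild algebras}\label{sec:wild}

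We call a function $f$ of primes finitely uniform if there are finitely many
$f_j\in\Q(Y)$ such that $f(p)\in\{f_j(p)\}_j$ for almost all $p$, and uniform if
one $f_j$ suffices. Both classes are closed under linear combinations with
coefficients in $\Q(p)$. If a lattice is (finitely) uniform, then so is each
coefficient of its zeta function $\zeta_{V(\Z_p)}(s)$.

\subsection{From zeta functions to point counts}

Let $\mcN_n$ be the $\Z$-scheme of pairs $(X,t)$, where $X$ is a ring
homomorphism $\mcA\to\Mat_n$ and $t$ is a matrix commuting with its image and
satisfying $t^n=0$. Given lattices $V_1,\dots,V_r$ and $h\in\N_0^r$, the
conditions $\hom(V_i,X)=h_i$ define a locally closed subscheme $\mcN_{n,h}$. We
call it a \define{Hom-stratum}.

\begin{lem}\label{lem:interpol}
If all $\mcA$-lattices are (finitely) uniform, then so is
$p\mapsto\#\mcN_{n,h}(\F_p)$, for every Hom-stratum.
\end{lem}

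\begin{proof}
Put $V_0=\mcA$ and $V^m=\bigoplus_{i=0}^rV_i^{m_i}$ for $m\in\N_0^{r+1}$. Let
$a_m(p)$ be the number of submodules of index $p^n$ in $V^m(\F_p[[t]])$. It is
(finitely) uniform by Proposition~\ref{prop:denef}. M\"obius inversion in the
lattice of $t$-stable submodules $X'\leq X$ gives
\[
 a_m(p)=\frac1{|\GL_n(\F_p)|}\sum_{(X,t)\in\mcN_n(\F_p)}\sum_{X'}
 \mu(X',X)\,|\Hom(V^m,X')|=\sum_\gamma c_\gamma(p)\,p^{m\cdot\gamma}.
\]
Here we have collected terms according to $\gamma=(\hom(V_i,X'))_{i=0}^r$. This
vector lies in a box $\{0,\dots,b\}^{r+1}$ independent of $p$, and $c_\gamma(p)$
is independent of $m$. If $\gamma_0=n$, then $X'=X$. Hence
$c_{(n,h)}(p)=\#\mcN_{n,h}(\F_p)/|\GL_n(\F_p)|$.

Let $m$ range over the same box. The matrix $(Y^{m\cdot\gamma})_{m,\gamma}$ is a
tensor power of a Vandermonde matrix, so it is invertible over $\Q(Y)$. Thus
$c_{(n,h)}$ is a $\Q(p)$-linear combination of finitely many $a_m$.
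\end{proof}

\begin{lem}\label{lem:irreg}
Let $\mcY$ be a quasi-projective $\Z$-scheme. Suppose that some irreducible
component of $\mcY_{\Qb}$ of maximal dimension has a non-constant rational map
to an abelian variety. Then $\#\mcY(\F_p)$ is not finitely uniform.
\end{lem}

\begin{proof}
Let $d=\dim\mcY_\Q$. Let $\mcY'$ be a smooth projective $\Q$-scheme birational
to the reduced union of the $d$-dimensional components of $\mcY_\Q$. By
assumption $H^1=H^1(\mcY'_{\Qb},\Q_\ell)$ is non-zero. The Weil conjectures and
Poincar\'e duality give, for large $p$,
\[
 \#\mcY(\F_p)=c_pp^d-a_pp^{d-1}+O(p^{d-1}).
\]
Here $c_p$ is a bounded integer and $a_p=O(p^{1/2})$ is the trace of Frobenius
on $H^1$, which is also an integer.

Suppose that the left-hand side is finitely uniform. Each rational function that
is used infinitely often takes infinitely many integer values, so it is a
polynomial, of degree at most $d$. Let $r$ be its coefficient of $Y^d$. At the
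primes where it is used we have $(c_p-r)p-a_p=O(1)$. This forces $c_p=r$ for
large $p$, and then $a_p=O(1)$.

By Chebotarev's theorem, the trace of the Galois group on $H^1$ takes finitely
many values. By continuity it equals $\dim H^1$ on an open subgroup, which
therefore acts unipotently. This is impossible, since the Frobenius eigenvalues
have absolute value $p^{1/2}$.
\end{proof}

\subsection{Hom-functions}

Let $R$ be a finite-dimensional $\Q$-algebra, $L$ a field of characteristic
zero, and $X$ an $R\otimes L$-module. The \define{Hom-function} of $X$ is the
map $\chi_X\colon U\mapsto\hom(U,X)$ on finite-dimensional $R$-modules. It is
unchanged by extending $L$. Taking $R=\mcA\otimes\Q$, each scheme-theoretic
point $\xi$ of $(\mcN_n)_\Q$ has a Hom-function $\chi_\xi$.

\begin{lem}\label{lem:isolate}
Let $G$ be an $\mcA\otimes K$-module of dimension $n$, where $K$ is a field of
characteristic zero. There is a Hom-stratum $\mcY$ such that $\mcY_\Q$ is
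non-empty and all its generic points have Hom-function $\chi_G$.
\end{lem}

\begin{proof}
Each function $\xi\mapsto\chi_\xi(U)$ is upper semicontinuous. So
$\mathcal Z=\{\xi\mid\chi_\xi\geq\chi_G\}$ is closed. As $(\mcN_n)_\Q$ is
noetherian, finitely many modules $U$ suffice to define it. For each generic
point $\eta$ of $\mathcal Z$ with $\chi_\eta\neq\chi_G$, add to this list a
module $U$ with $\chi_\eta(U)>\chi_G(U)$. Choose lattices $V_i$ spanning the
listed modules, and let $\mcY$ be the stratum containing $(G,0)$. Then $\mcY_\Q$
is open in $\mathcal Z$ and contains none of these points $\eta$.
\end{proof}

\begin{lem}\label{lem:pp}
Let $N$ be an $R\otimes K$-module, where $K$ is a countable field. Suppose that,
as an $R$-module, $N$ has a direct summand $H$ such that $\Delta=\End_R(H)$ is a
field. If $N'$ is an $R\otimes L$-module with $\chi_{N'}=\chi_N$, then there is
a ring homomorphism $\Delta\to\Mat_m(L)$ with $1\leq m\leq\dim_KN$.
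\end{lem}

\begin{proof}
A \emph{pp-formula} $\phi(v_1,\dots,v_r)$ asserts that there is a tuple $w$ such
that $(v,w)$ satisfies a given finite system of homogeneous $R$-linear
equations. If $U$ is the module presented by this system and $u\in U^r$ is the
image of $v$, then the solution set is $\phi(N)=\{f(u)\mid f\in\Hom_R(U,N)\}$.
Every pair $(U,u)$ with $U$ finite-dimensional arises in this way. Hence
\[
 \dim_K\phi(N)=\chi_N(U)-\chi_N(U/\langle u\rangle)=\dim_L\phi(N').
\]
Applying this to $\phi$ and to $\phi\wedge\psi$ shows that
\begin{equation}\label{eq:pp}
 \phi(N)\subseteq\psi(N)\iff\phi(N')\subseteq\psi(N').
\end{equation}

Let $\mathcal E=\End_R(N)$, which contains $K$. We claim that every
$\mathcal E$-submodule of $N^r$ has the form $\phi(N)$; cf.~\cite{CB92}. Such a
submodule is finitely generated, and sums of solution sets are solution sets. So
it suffices to treat $\mathcal Ev$ for $v\in N^r$. Write $N$ as the union of an
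increasing sequence of $R$-submodules $U_i$, finite-dimensional over $\Q$ and
containing the entries of $v$. The decreasing $K$-spaces $\Hom_R(U_i,N)v$
stabilize at some $\phi(N)\supseteq\mathcal Ev$. For $v'\in\phi(N)$, the sets of
maps $U_i\to N$ sending $v$ to $v'$ form an inverse system of non-empty
finite-dimensional affine $K$-spaces. Its limit is non-empty by the
Mittag-Leffler condition. Thus $v'\in\mathcal Ev$, which proves the claim.

Let $e\in\mathcal E$ be a projection onto $H$, so that $e\mathcal Ee=\Delta$.
Take $0\neq v\in H$ and a simple quotient $P=P_1/P_2$ of $P_1=\mathcal Ev$. Then
$eP\neq0$. So $P$ is the quotient of $\mathcal Ee\otimes_\Delta eP$ by its
largest submodule killed by $e$. As $\Delta$ is commutative, its action on $eP$
induces an action on $P$ by $\mathcal E$-endomorphisms.

By the claim there are pp-formulae $\phi_1$ and $\phi_2$ defining $P_1$ and
$P_2$. For each $\delta\in\Delta$ there is also a pp-formula $\rho_\delta$
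defining the preimage in $P_1^2$ of the graph of $\delta$. The statement that
$\rho_\delta$ defines an endomorphism of $\phi_1/\phi_2$ is a conjunction of
inclusions between pp-formulae. So are the statements that $\rho_1$ defines the
identity, and that $\rho_{\delta+\delta'}$ and $\rho_{\delta\delta'}$ define the
sum and the composite. By \eqref{eq:pp} they all hold in $N'$. Hence $\Delta$
acts $L$-linearly on $\phi_1(N')/\phi_2(N')$, which has dimension $\dim_KP$.
\end{proof}

\begin{prop}\label{prop:curve}
Let $\Ab$ be wild. There are a smooth projective plane curve $C$ over $\Q$, a
field $K$ of characteristic zero, and an $\mcA\otimes K$-module $G$ with the
following property. If $X$ is an $\mcA\otimes L$-module with $\chi_X=\chi_G$,
then there is a ring homomorphism $\Q(C)\to\Mat_m(L)$ for some $m\geq1$ smaller
than the gonality of $C_{\Qb}$.
\end{prop}

\begin{proof}
Let $S$ be the path algebra over $\Q$ of the quiver with two vertices and three
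parallel arrows. For a field $\Omega\supseteq\Q$ and $a,b\in\Omega$, let
$H(\Omega;a,b)$ be the representation with $\Omega$ at both vertices and maps
$1,a,b$. It is indecomposable and not injective over $S\otimes\Omega$.

Apply Theorem~\ref{thm:wild} to $S\otimes\Qb$. The bimodule has a model $B$ over
a number field $F$. For $\Omega\supseteq F$, let $\Phi$ be the tensor functor of
$B\otimes_F\Omega$ and let $\Psi$ be its right adjoint. We claim that the unit
$H\to\Psi\Phi H$ is a split monomorphism for every $H=H(\Omega;a,b)$.

First let $\Omega=\Qb$, and take an almost split sequence
$0\to H\to H'\to H''\to0$. If the unit does not split, then it factors through
$H\to H'$. By adjunction $\Phi H\to\Phi H'$ then splits. So
$\Phi H'\cong\Phi(H\oplus H'')$, whence $H'\cong H\oplus H''$. A short exact
sequence of finite-dimensional modules with this property splits, which is a
contradiction. The claim for all $a,b$ is a first-order statement over $F$, so
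it holds over every algebraically closed $\Omega\supseteq F$. It descends to
arbitrary $\Omega$, because a retraction is a solution of a system of linear
equations.

Put $\beta=\dim_\Q B$. Let $C$ be the Fermat curve of degree $2\beta^2+2$, with
affine coordinates $a,b$. By M.~Noether's theorem its gonality is $2\beta^2+1$.
Set
\[
 K=F(C),\qquad G=\Phi H(K;a,b),\qquad N=\Hom_{\mcA}(B,G).
\]
Then $\dim_KG\leq2\beta$, and $N$ is an $S\otimes K$-module of dimension at most
$2\beta^2$. The separability idempotent of $F\otimes_\Q F$ projects $N$ onto the
$S$-submodule $\Psi G$ of $F$-linear maps. By the claim, $H(K;a,b)$ is a direct
summand of $\Psi G$. As an $S$-module, it is a sum of copies of
$H=H(\Q(C);a,b)$. So $H$ is a direct summand of $N$. Its $S$-endomorphisms are
the $\Q[a,b]$-linear maps of $\Q(C)$, whence $\End_S(H)=\Q(C)$.

Suppose that $\chi_X=\chi_G$, and put $N'=\Hom_\mcA(B,X)$. By adjunction,
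\[
 \chi_{N'}(U)=\chi_X(B\otimes_SU)=\chi_G(B\otimes_SU)=\chi_N(U).
\]
Lemma~\ref{lem:pp} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

By Corollary~\ref{cor:tame}, (1) implies (3). Statement (3) implies (2) upon
identifying the variables. It remains to show that (2) fails if $\Ab$ is wild.

Take $C$ and $G$ as in Proposition~\ref{prop:curve}, and $\mcY$ as in
Lemma~\ref{lem:isolate}. Let $L$ be the function field of any irreducible
component of $\mcY_{\Qb}$. The universal module over $L$ has Hom-function
$\chi_G$. So $\Q(C)\otimes_\Q L$ has a simple module whose dimension $m$ over
$L$ is smaller than the gonality of $C_{\Qb}$. This module is the residue field
of a closed point of $C_L$ of degree $m$ that lies over the generic point of
$C$. That closed point gives an $L$-point of $\Sym^mC$ which is not defined over
$\Qb$.

As $m$ is smaller than the gonality, the map $\Sym^mC\to\Pic^mC$ is injective on
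geometric points. Hence the component has a non-constant rational map to the
Jacobian of $C$. By Lemma~\ref{lem:irreg}, the function $\#\mcY(\F_p)$ is not
finitely uniform. By Lemma~\ref{lem:interpol}, neither is some $\mcA$-lattice.
\qed

\subsection{Proof of Theorem~\ref{thm:B}}

The condition is sufficient by Corollary~\ref{cor:tame}. Conversely, assume that
all $\mcA$-lattices are uniform.

Let $M$ be an indecomposable $\Ab$-module of dimension $n$. Take a left almost
split map $M\to M'$, with cokernel $M''$. The multiplicity of $M$ as a direct
summand of a module $X$ is
\[
 \hom(M,X)-\hom(M',X)+\hom(M'',X).
\]
Choose models of $M,M',M''$ over a finite Galois extension $F/\Q$. Regard them
as $\mcA\otimes\Q$-modules and choose lattices $V_1,V_2,V_3$ spanning them. Then
$V_1\otimes\Qb=\bigoplus_{\sigma\in\Gal(F/\Q)}M^\sigma$, and likewise for $V_2$
and $V_3$. So $\hom(V_1,X)-\hom(V_2,X)+\hom(V_3,X)$ is positive if and only if a
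conjugate of $M$ is a direct summand of $X$.

Let $\mcY\subseteq\mcN_n$ be the Hom-stratum for $V_1,V_2,V_3$ that contains
$(M,0)$. Its $\Qb$-points are the pairs $(X,t)$ with $X$ isomorphic to a
conjugate of $M$. It is thus a disjoint union of constructible sets, indexed by
these conjugates and permuted transitively by $\Gal(F/\Q)$. The same holds
modulo almost all primes.

Suppose that $M$ has at least two non-isomorphic conjugates. By Jordan's lemma
some element of $\Gal(F/\Q)$ fixes none of them. By Chebotarev's theorem,
$\mcY(\F_p)$ is then empty for infinitely many $p$. But it is non-empty for
almost all $p$ that split completely in $F$. So $\#\mcY(\F_p)$ is not uniform,
contrary to Lemma~\ref{lem:interpol}.

Hence all indecomposables are Galois-invariant. For each $n$, the set
$\ind_n(\Qb)$ is then identified with a constructible set all of whose
$\Qb$-points are rational, so it is finite. By the second Brauer--Thrall
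theorem~\cite{Bau}, an algebra over $\Qb$ with finitely many indecomposables in
each dimension has finitely many altogether. \qed

\section{Dynkin quivers over arbitrary valuation rings}\label{sec:dynkin}

Let $\msfQ$ be a Dynkin quiver. Let $\lri$ be a cDVR with uniformizer $\pi$ and
residue field $k$, and put $R=\lri\msfQ$. The standard resolution of a
representation gives, for $R$-modules $X$ and $X'$, a long exact sequence
\begin{equation}\label{eq:les}
 \cdots\to\Ext^m_R(X,X')\to\bigoplus_i\Ext^m_\lri(X_i,X'_i)
 \to\bigoplus_{i\to j}\Ext^m_\lri(X_i,X'_j)\to\cdots.
\end{equation}
For finite $\lri$-modules, $\Hom_\lri$ and $\Ext^1_\lri$ have the same size. So
finite $R$-modules satisfy
\begin{equation}\label{eq:euler}
 |\Ext^1_R(X,X')|=|\Hom_R(X,X')|\cdot|\Ext^2_R(X,X')| .
\end{equation}

\subsection{The root filtration}

We recall some facts on reflection functors; see \cite{BGP} and
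\cite[Sec.~4]{Lus}. The longest element $w_0$ of the Weyl group has a reduced
expression $s_{i_1}\cdots s_{i_\nu}$ such that $i_a$ is a sink of
$\msfQ_a=s_{i_{a-1}}\cdots s_{i_1}\msfQ$ for all $a$. The functor $\Sigma_a$
from representations of $\msfQ_{a+1}$ to those of $\msfQ_a$ replaces $X_{i_a}$
by the cokernel of $X_{i_a}\to\bigoplus_{i_a\to j}X_j$. Call $X$ \emph{good} if
this map is injective. Subrepresentations of good representations are good. On
good representations, $\Sigma_a$ is exact and acts on length vectors by
$s_{i_a}$.

Let $M_a^{(a)}$ be the representation of $\msfQ_a$ with $\Z$ at $i_a$ and zero
elsewhere. For $b<a$ put $M_a^{(b)}=\Sigma_bM_a^{(b+1)}$, and write
$M_a=M_a^{(1)}$. When this construction is carried out over a field, all the
maps whose cokernels are taken are injective. Over $\Z$ they are therefore split
injective. So the $M_a^{(b)}$ are lattices, their construction commutes with
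tensoring by any abelian group $N$, and $M_a^{(b)}\otimes N$ is good for $b>1$.

The $M_a$ are the lattices $M_\alpha$ of Theorem~\ref{thm:E}. Over any field
they give all indecomposables and have only scalar endomorphisms. Moreover,
$\Hom(M_a,M_b)=0$ for $a>b$ and $\Ext^1(M_a,M_b)=0$ for $a\leq b$. Consequently
the map
\[
 d_{ab}\colon\bigoplus_i\Hom_\Z(M_{a,i},M_{b,i})\to
 \bigoplus_{i\to j}\Hom_\Z(M_{a,i},M_{b,j})
\]
is split injective for $a>b$ and surjective for $a\leq b$. Let $h_{ab}$ be the
rank of its kernel. For $X=M_a\otimes N$ and $X'=M_b\otimes N'$, with
$\lri$-modules $N$ and $N'$, the second map in \eqref{eq:les} is
$d_{ab}\otimes\Ext^m_\lri(N,N')$. Hence
\begin{equation}\label{eq:ext}
 \Ext^m_R(M_a\otimes N,M_b\otimes N')\cong\Ext^m_\lri(N,N')^{h_{ab}}
 \qquad\text{if $m=0$ or $a\leq b$.}
\end{equation}

\begin{lem}\label{lem:filt}
Every finite $R$-module $X$ has a unique filtration
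$X=X^1\supseteq\dots\supseteq X^{\nu+1}=0$ with
$X^a/X^{a+1}\cong M_a\otimes N_a$ for finite $\lri$-modules $N_a$. Moreover,
$|\Hom_R(M_a(\lri),X)|=\prod_b|N_b|^{h_{ab}}$.
\end{lem}

\begin{proof}
Put $X^{(1)}=X$. Given the representation $X^{(a)}$ of $\msfQ_a$, consider the
map $\bigoplus_{j\to i_a}X^{(a)}_j\to X^{(a)}_{i_a}$. Let $N_a$ be its cokernel,
and obtain $X^{(a+1)}$ by placing its kernel at the vertex $i_a$. Then
$X^{(a+1)}$ is good, and there is an exact sequence
\[
 0\to\Sigma_aX^{(a+1)}\to X^{(a)}\to M_a^{(a)}\otimes N_a\to0 .
\]
Let $d$ be the length vector of $X^{(\nu+1)}$. By descending induction on $b$,
the representation $X^{(b)}$ has a filtration with factors
$M_b^{(b)}\otimes N_b,\dots,M_\nu^{(b)}\otimes N_\nu$, from the top down,
followed by a subrepresentation with length vector $s_{i_b}\cdots s_{i_\nu}d$.
For $b=1$ we get $w_0d\geq0$, which forces $d=0$. This proves existence.
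Uniqueness follows from \eqref{eq:ext}, since $h_{ab}=0$ for $a>b$.

Finally, the connecting maps
$\Hom(M_a(\lri),X^b/X^{b+1})\to\Ext^1(M_a(\lri),X^{b+1})$ vanish. Indeed, by
\eqref{eq:ext} the source is zero if $a>b$, and the target is zero if $a\leq b$.
\end{proof}

Write $\ell(X)=(\operatorname{length}N_a)_a$ and
$\overline X=X\otimes^{\mathbf L}_\lri k\in D^b(k\msfQ)$.

\begin{prop}\label{prop:mass}
For $\ell\in\N_0^\nu$ and $\Xi\in D^b(k\msfQ)$, the sum of $|\Aut_RX|^{-1}$ over
the finite $R$-modules $X$ with $\ell(X)=\ell$ and $\overline X\cong\Xi$ is the
same for all cDVRs with residue field $k$.
\end{prop}

\begin{proof}
We use induction on the number of non-zero entries of $\ell$, the case $\ell=0$
being trivial. Let $\ell_a$ be the first such entry. By Lemma~\ref{lem:filt},
each $X$ has a unique submodule $X'$ with factors of index greater than $a$ such
that the quotient has the form $X''=M_a\otimes N$. By the usual count of
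extensions, the sum therefore equals
\[
 \sum_{X',X''}\frac1{|\Aut X'||\Aut X''|}\cdot
 \frac{\#\{\xi\in\Ext^1_R(X'',X')\mid\overline{X_\xi}\cong\Xi\}}
 {|\Hom_R(X'',X')|},
\]
where $X_\xi$ is the middle term of $\xi$. By \eqref{eq:ext} we have
$\Ext^2_R(X'',X')=0$. By \eqref{eq:euler}, the last fraction is thus the
proportion of classes $\xi$ with $\overline{X_\xi}\cong\Xi$.

Consider the homomorphism of finite groups
\[
 \Ext^1_R(X'',X')\to
 \Hom_{D(k\msfQ)}\bigl(\overline{X''},\overline{X'}[1]\bigr)
 =\Hom_{D(R)}\bigl(X'',\overline{X'}[1]\bigr),\qquad\xi\mapsto\overline\xi .
\]
The triangle $X'\xrightarrow{\pi}X'\to\overline{X'}\to X'[1]$ shows that its
cokernel embeds in $\Ext^2_R(X'',X')=0$. So $\overline\xi$ is uniformly
distributed. Since $\overline{X_\xi}[1]$ is the cone of $\overline\xi$, the
proportion depends only on the objects $\overline{X'}$, $\overline{X''}$, and
$\Xi$ of $D^b(k\msfQ)$.

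The weighted number of modules $X'$ with given $\overline{X'}$ depends only on
$k$, by induction. If $N$ has elementary divisor type $\lambda$ with $r$ parts,
then $\overline{X''}\cong(M_a\otimes k)^r\oplus(M_a\otimes k)^r[1]$. Moreover,
$|\Aut X''|=|\Aut_\lri N|$ depends only on $\lambda$ and $q$. The proposition
follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:E}}

We first show that $\zeta_{V(\lri)}$ depends only on $k$. Write $\bfx^X$ for the
monomial given by the length vector of $X$. Let $\mu(S)$ be the M\"obius
invariant of the submodule lattice of a finite module $S$. It vanishes unless
$S$ is semisimple, and in that case $S$ is a $k\msfQ$-module. M\"obius
inversion, the count of extensions, and \eqref{eq:euler} give
\begin{align*}
 \zeta_{V(\lri)}(\bfx)
 &=\sum_X\frac{\bfx^X}{|\Aut X|}\sum_{X'\leq X}\mu(X/X')\,|\Hom_R(V(\lri),X')|\\
 &=\sum_{S\text{ semisimple}}\frac{\mu(S)\,\bfx^S}{|\Aut S|}
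 \sum_{X'}\frac{|\Hom_R(V(\lri),X')|\,|\Ext^2_R(S,X')|}{|\Aut X'|}\,\bfx^{X'}.
\end{align*}
By Lemma~\ref{lem:filt}, both $\bfx^{X'}$ and $|\Hom_R(V(\lri),X')|$ are
determined by $q$ and $\ell(X')$. Since
$\Ext^1_\lri(S_i,N)\cong\Hom_k(S_i,N/\pi N)$, the sequence \eqref{eq:les} yields
\[
 \Ext^2_R(S,X')\cong\Ext^1_{k\msfQ}(S,X'/\pi X').
\]
This is determined by $S$ and $\overline{X'}$, because
$X'/\pi X'=H^0(\overline{X'})$. By Proposition~\ref{prop:mass}, the inner sum
depends only on $k$.

We may therefore assume that $\lri=k[[t]]$. Here $q_M=q$ for all $M$, and the
numbers $h_M$ are the $h_\alpha$, for every $k$. Theorem~\ref{thm:D} gives the
denominator and the degree bounds. By Ringel's theorem~\cite{Rin90}, the Hall
numbers of $k\msfQ$ are values at $q$ of polynomials over $\Z$ that depend only
on the multiplicities of the indecomposable summands. By Theorem~\ref{thm:C},
the finitely many coefficients of the numerator are then also given by
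polynomials in $q$ over $\Z$. \qed

\begin{thebibliography}{99}

\bibitem{Bau} R.~Bautista. On algebras of strongly unbounded representation
type. \emph{Comment. Math. Helv.}, 60:392--399, 1985.

\bibitem{BDZZ} R.~Bautista, Yu.~A. Drozd, X.~Zeng, and Y.~Zhang. On Hom-spaces
of tame algebras. \emph{Cent. Eur. J. Math.}, 5:215--263, 2007.

\bibitem{BGP} I.~N. Bernstein, I.~M. Gelfand, and V.~A. Ponomarev. Coxeter
functors and Gabriel's theorem. \emph{Russian Math. Surveys}, 28(2):17--32,
1973.

\bibitem{BR} C.~J. Bushnell and I.~Reiner. Zeta functions of arithmetic orders
and Solomon's conjectures. \emph{Math. Z.}, 173:135--161, 1980.

\bibitem{CL} R.~Cluckers and F.~Loeser. Constructible exponential functions,
motivic Fourier transform and transfer principle. \emph{Ann. of Math. (2)},
171:1011--1065, 2010.

\bibitem{CB91} W.~Crawley-Boevey. Tame algebras and generic modules. \emph{Proc.
London Math. Soc. (3)}, 63:241--265, 1991.

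\bibitem{CB92} W.~Crawley-Boevey. Modules of finite length over their
endomorphism rings. In \emph{Representations of algebras and related topics},
London Math. Soc. Lecture Note Ser. 168, pages 127--184. 1992.

\bibitem{Dro} Yu.~A. Drozd. Tame and wild matrix problems. In
\emph{Representation theory II}, Lecture Notes in Math. 832, pages 242--258.
Springer, 1980.

\bibitem{dS} M.~du Sautoy. A nilpotent group and its elliptic curve:
non-uniformity of local zeta functions of groups. \emph{Israel J. Math.},
126:269--288, 2001.

\bibitem{dSG} M.~du Sautoy and F.~Grunewald. Analytic properties of zeta
functions and subgroup growth. \emph{Ann. of Math. (2)}, 152:793--833, 2000.

\bibitem{FH} N.~J. Fine and I.~N. Herstein. The probability that a matrix be
nilpotent. \emph{Illinois J. Math.}, 2:499--504, 1958.

\bibitem{GP} L.~Gregory and M.~Prest. Representation embeddings, interpretation
functors and controlled wild algebras. \emph{J. Lond. Math. Soc. (2)},
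94:747--766, 2016.

\bibitem{GSS} F.~J. Grunewald, D.~Segal, and G.~C. Smith. Subgroups of finite
index in nilpotent groups. \emph{Invent. Math.}, 93:185--223, 1988.

\bibitem{LMV} S.~Lee, J.~Maglione, and C.~Voll. Strong uniformity of integral
representation zeta functions of forest quivers. arXiv:2612.05568, 2026.

\bibitem{LV} S.~Lee and C.~Voll. Zeta functions of integral nilpotent quiver
representations. \emph{Int. Math. Res. Not. IMRN}, (4):3460--3515, 2023.

\bibitem{Lov} L.~Lov\'asz. Operations with structures. \emph{Acta Math. Acad.
Sci. Hungar.}, 18:321--328, 1967.

\bibitem{Lus} G.~Lusztig. Canonical bases arising from quantized enveloping
algebras. \emph{J. Amer. Math. Soc.}, 3:447--498, 1990.

\bibitem{MV} J.~Maglione and C.~Voll. Hall--Littlewood polynomials, affine
Schubert series, and lattice enumeration. arXiv preprint, 2024.

\bibitem{Rin90} C.~M. Ringel. Hall algebras. In \emph{Topics in algebra, Part
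1}, Banach Center Publ. 26, pages 433--447. 1990.

\bibitem{Rin18} C.~M. Ringel. Quiver Grassmannians for wild acyclic quivers.
\emph{Proc. Amer. Math. Soc.}, 146:1873--1877, 2018.

\bibitem{Ros15} T.~Rossmann. Computing topological zeta functions of groups,
algebras, and modules, I. \emph{Proc. Lond. Math. Soc. (3)}, 110:1099--1134,
2015.

\bibitem{Ros17} T.~Rossmann. Enumerating submodules invariant under an
endomorphism. \emph{Math. Ann.}, 368:391--417, 2017.

\bibitem{Sch} O.~Schiffmann. Indecomposable vector bundles and stable Higgs
bundles over smooth projective curves. \emph{Ann. of Math. (2)}, 183:297--362,
2016.

\bibitem{SS} D.~Simson and A.~Skowro\'nski. \emph{Elements of the representation
theory of associative algebras. Vol.~3}. Cambridge University Press, 2007.

\bibitem{Sol} L.~Solomon. Zeta functions and integral representation theory.
\emph{Advances in Math.}, 26:306--326, 1977.

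\bibitem{Zwa} G.~Zwara. Degenerations of finite-dimensional modules are given by
extensions. \emph{Compositio Math.}, 121:205--218, 2000.

\end{thebibliography}

\end{document}
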